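\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Ov}{Ov}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\SEP}{SEP}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Asymptotically optimal foams]{Asymptotically optimal foams from a variational problem with a topological constraint}
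\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the leading constant in two foam problems in high dimension. The least area of a set meeting every non-contractible loop of $\R^d/\Z^d$ is $(1+o(1))\pi\sqrt{2d}$. This closes a gap of a factor $3.04$ in the ``spherical cubes'' problem. In Kelvin's problem of dividing $\R^d$ into cells of equal volume, the least perimeter per cell is $\sqrt2+o(1)$ times that of a ball, and lattice tilings reach this value. As in work of Novack, Restrepo and Skorobogatova, we impose the spanning condition on a level set of a function and minimize a Dirichlet energy. For every flat torus, this problem gives the exact asymptotics of the Plateau problem on the powers of the torus. The lower bounds rely on the Gaussian multi-bubble theorem of Milman and Neeman.
\end{abstract}

\maketitle
\tableofcontents

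\section{Introduction}

\subsection{Background}
This paper concerns least area problems for foams whose dimension tends to infinity. Let $L\subset\R^n$ be a lattice and $\T_L=\R^n/L$. A closed set $K\subset \T_L$ is {\bf spanning} if
\begin{equation}\label{eq:span}
K\cap\gamma\neq\varnothing\qquad\text{for every non-contractible loop $\gamma$ in $\T_L$.}
\end{equation}
This is a spanning condition of the kind used by Harrison and Pugh \cite{HP16}, with the topology of the torus in place of a wire frame. Consider the minimization problems
\begin{align}
\A(L)&=\inf\Big\{\frac{\Hm^{n-1}(K)}{|\T_L|}\,:\,K\text{ is closed and spanning}\Big\},\label{eq:A}\\
\F(L)&=\inf\Big\{\frac{P(D)}{2|D|}\,:\,\{D+g\}_{g\in L}\text{ is a partition of }\R^n\Big\}.\label{eq:F}
\end{align}
Here $P$ is the perimeter, and the factor $2$ is there because each wall is shared by two cells. Cutting the torus along a spanning set produces a fundamental domain, so $\F(L)\le\A(L)$; see Lemma \ref{l:lift}. Dropping periodicity leads to Kelvin's problem \cite{Tho87},
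\begin{equation}\label{eq:K}
\K(d)=\inf\Big\{\liminf_{R\to\infty}\frac{1}{2|B_R|}\sum_iP(E_i;B_R)\,:\,\{E_i\}\text{ is a partition of $\R^d$, } |E_i|=1\Big\}.
\end{equation}

Problem \eqref{eq:K} was solved in the plane by Hales \cite{Hal01}, while in $\R^3$ Kelvin's candidate was beaten by Weaire and Phelan \cite{WP94}. Fundamental domains of least perimeter were studied in low dimensions by Choe \cite{Cho89}. Feige, Kindler and O'Donnell \cite{FKO07} asked how the optimal area for $\Z^d$ grows with $d$, and related this to parallel repetition of games. Building on work of Raz \cite{Raz11}, Kindler, O'Donnell, Rao and Wigderson \cite{KORW08} proved that the order is $\sqrt d$, as for a ball, and called the resulting tiles spherical cubes. Alon and Klartag \cite{AK09} gave a proof through Cheeger's inequality. Together with the isoperimetric inequality in each cell, these results give
\begin{equation}\label{eq:known}
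(1+o(1))\sqrt{\pi e d/2}\ \le\ \K(d)\ \le\ \F(\Z^d)\ \le\ \A(\Z^d)\ \le\ 2\pi\sqrt d .
\end{equation}
The two ends differ by the factor $\sqrt{8\pi/e}\approx3.04$. Later work treats tiles which are permutation symmetric \cite{BM21} or convex \cite{NR23}. To our knowledge the leading constant had not been determined in any of the three problems, and the constant on the left of \eqref{eq:known} had not been improved.

We phrase an auxiliary problem as in the work of Novack, Restrepo and Skorobogatova \cite{NRS24}, which builds on \cite{MNR23}. There the spanning condition is imposed on a level set of a function, and area is replaced by a Dirichlet-type energy. Their analysis exploits the fact that a function with this constraint behaves locally like a family of segregated functions. On a torus, the corresponding problem is
\begin{equation}\label{eq:Lambda}
\Lambda(L)=\inf\Big\{\int_{\T_L}|\nabla v|^2\,:\,v\in \mathrm{Lip}(\T_L;[0,\infty)),\ \int_{\T_L}v^2=1,\ \{v=0\}\text{ is spanning}\Big\}.
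\end{equation}
For example $\Lambda(\Z)=\pi^2$, with minimizer $\sqrt2\,|\sin\pi x|$. In \cite{MNR23} the Plateau problem arises from such energies in a sharp interface limit. We show that the two problems are also linked, with an exact constant, in the limit of large dimension.

\subsection{Main results}
Our first two results determine the leading constants in \eqref{eq:known}. Throughout, $C$ denotes an absolute constant.

\begin{theorem}[Optimal spherical cubes]\label{t:cubes}
For every $d\geq1$,
\[
(1-Cd^{-1/5})\,\pi\sqrt{2d}\ \le\ \F(\Z^d)\ \le\ \A(\Z^d)\ \le\ \pi\sqrt{2d}.
\]
In particular, the least perimeter of a set tiling $\R^d$ by $\Z^d$ is $(2\sqrt2\,\pi+o(1))\sqrt d$.
\end{theorem}

\begin{theorem}[Kelvin's problem in high dimension]\label{t:kelvin}
We have $\K(d)=(1+O(d^{-1/3}))\sqrt{\pi ed}$. More precisely, let $d\ge2$.

\smallskip
\noindent{\bf (i):} If $\{E_i\}_{i\ge0}$ is a partition of $\R^d$ with $|E_i|\le1$ for all $i\ge1$, then
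\[
\frac12\sum_{i\ge0}P(E_i)\ \ge\ (1-7d^{-1/3})\sqrt{\pi ed}\ \sum_{i\ge1}|E_i| .
\]

\noindent{\bf (ii):} There is a lattice $L\subset\R^d$ with $|\T_L|=1$ and $\F(L)\le\A(L)\le(1+Cd^{-2/3})\sqrt{\pi ed}$.
\end{theorem}

A ball of unit volume has perimeter $(1+o(1))\sqrt{2\pi ed}$. Filling space with equal cells therefore costs asymptotically a factor $\sqrt2$, and using the lattice $\Z^d$ costs a further factor $\sqrt{2\pi/e}\approx1.52$. The constant in Theorem \ref{t:cubes} is the case $L=\Z$ of a general relation between \eqref{eq:A} and \eqref{eq:Lambda}.

\begin{theorem}[The Plateau problem on powers of a torus]\label{t:general}
For every lattice $L\subset\R^n$ we have $\A(L)\le\sqrt{2\Lambda(L)}$. Moreover, the product lattices $L^k\subset\R^{nk}$ satisfy
\[
\lim_{k\to\infty}\frac{\F(L^k)}{\sqrt k}=\lim_{k\to\infty}\frac{\A(L^k)}{\sqrt k}=\sqrt{2\Lambda(L)}.
\]
\end{theorem}

We also obtain the sharp constant for random partitions of bounded diameter. Let $\SEP(d)$ be the infimum of those $s$ for which there is a random labeling $\ell:\R^d\to\mathbb N$, jointly measurable in the point and the randomness, whose level sets have diameter at most $1$ and which satisfies $\Prob(\ell(x)\ne\ell(y))\le s|x-y|$ for all $x,y$. This separation modulus is known to be of order $\sqrt d$; see \cite{CCGGP98,Nao24}.

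\begin{corollary}[Separation modulus of Euclidean space]\label{c:sep}
$\SEP(d)=(1+O(d^{-1/3}))\,2\sqrt{d/\pi}$.
\end{corollary}

\begin{remark}[Scope of the results]
The results are sharp to leading order only. We do not identify minimizers in any fixed dimension, and we do not claim that the error terms are optimal. Cells are not required to be connected or convex.
\end{remark}

\subsection{Discussion}

\subsubsection{Commentary on the proofs and plan of the article}
Section \ref{s:segregation} studies \eqref{eq:Lambda}. On the universal cover, the spanning condition says that a function and its lattice translates are segregated. We show that the bound $\int|\nabla w|^2\ge\Lambda(L)\int w^2$ is stable when the translates are allowed a small overlap. A similar link between spanning and segregation appears in \cite{NRS24}. The free boundary regularity proved there is not needed.

In Section \ref{s:upper} we pass from functions to sets. We take randomly weighted translates of $v^2$ and let $K$ be the set where the largest two are equal. The expected area of $K$ is bounded using the coarea formula.

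Section \ref{s:lower} goes in the opposite direction. The isoperimetric inequality treats the cells one at a time and so misses the factor $\sqrt2$. We treat them together by applying the theorem of Milman and Neeman \cite{MN22} in a Gaussian window around each point. This bounds the area below by the mean of $\sqrt{\log(1/p)}$, where $p$ is the heat flow of the indicator of a cell. The rate at which $\log(1/p)$ grows is a Dirichlet energy. In Section \ref{s:main} we bound that energy below, by the logarithmic Sobolev inequality for Kelvin's problem, and by applying Section \ref{s:segregation} in each factor for $L^k$.

\subsubsection{Further remarks}

\begin{remark}[Origins of the upper bound]
Random translates of the first eigenfunction of the cube already appear in \cite{KORW08,AK09}, where pieces of the torus are carved out one after another. We gain a factor $\sqrt2$ by using competing exponential clocks instead. This coupling is well known; see \cite{BNS13,AS19,LA19}. The constant $\sqrt{\pi e}$ is also that of Poisson--Voronoi tessellations, whose high-dimensional geometry is studied in \cite{AS08}. The main content of Theorem \ref{t:kelvin} is thus the lower bound.
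\end{remark}

\begin{remark}[Origins of the lower bound]
The use of the heat flow for isoperimetric inequalities of a single set goes back to \cite{Led94,BL96}, and the computation in Lemma \ref{l:entropy} is modeled on that of Gross \cite{Gro75}. For games, relaxations by non-negative vectors with disjoint supports are known to control parallel repetition up to constant or logarithmic losses \cite{BHHRRS08,DS14}. Theorem \ref{t:general} is a geometric counterpart with no loss.
\end{remark}

\subsection{Notation}
We write $|E|$ for Lebesgue measure, $B_R$ for the open ball of radius $R$ about the origin, $\pr:\R^n\to\T_L$ for the projection, and $Q$ for a half-open fundamental parallelepiped of $L$. A partition is a countable family of measurable sets which are disjoint and cover $\R^n$ up to null sets. Its {\bf interface measure} is $\mu=\frac12\sum_i|D\one_{E_i}|$. If the cells have locally finite perimeter, a point lies in at most two of the reduced boundaries $\partial^*E_i$, so
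\begin{equation}\label{eq:two}
\mu(Z)\le\Hm^{n-1}\Big(Z\cap\bigcup_i\partial^*E_i\Big)\qquad\text{for every Borel set }Z.
\end{equation}
A set has locally finite perimeter if its topological boundary has locally finite $\Hm^{n-1}$ measure. We refer to \cite{AFP00} for these facts. Finally, $G_t(x)=(4\pi t)^{-n/2}e^{-|x|^2/4t}$ is the heat kernel.

\section{Spanning, segregation and stability}\label{s:segregation}

For non-negative $w\in L^2(\R^n)$ define the {\bf overlap}
\[
\Ov(w)=\int_{\T_L}\Big(\sum_{g\in L}w(x+g)^2-\max_{g\in L}w(x+g)^2\Big)\,dx.
\]
It is invariant under all translations of $w$. It is continuous on $L^2$, because $w\mapsto\max_gw(\cdot+g)$ is $1$-Lipschitz from $L^2(\R^n)$ to $L^2(\T_L)$. The goal of this section is the following estimate.

\begin{theorem}[Stability of the spanning constraint]\label{t:stability}
For every lattice $L\subset\R^n$ and $\e\in(0,1)$ there is $\kappa=\kappa(L,\e)$ such that
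\begin{equation}\label{eq:stability}
\int_{\R^n}|\nabla w|^2+\kappa\Ov(w)\ \ge\ (\Lambda(L)-\e)\int_{\R^n}w^2
\end{equation}
for all non-negative $w\in W^{1,2}(\R^n)$. If $L=\Z$, one can take $\kappa=C\e^{-2}$.
\end{theorem}

\subsection{Lifting the constraint}

\begin{lemma}[Spanning sets and fundamental domains]\label{l:lift}
A closed set $K\subset\T_L$ is spanning if and only if $\pr$ maps some open set $D\subset\R^n$ bijectively onto $\T_L\setminus K$. Moreover, $\F(L)\le\A(L)$.
\end{lemma}

\begin{proof}
If $K$ is spanning, every loop in $\T_L\setminus K$ is contractible in $\T_L$. Each component of $\T_L\setminus K$ therefore lifts homeomorphically to $\R^n$, and we let $D$ be the union of one lift of each. Conversely, given $D$, the map $\pr|_D$ is a homeomorphism onto $\T_L\setminus K$. Any loop avoiding $K$ then lifts to a loop, and so is contractible.

Now let $K$ be spanning with $\Hm^{n-1}(K)<\infty$. The open sets $D+g$ are disjoint and cover $\R^n\setminus\pr^{-1}(K)$, so they form a partition and their boundaries lie in $\pr^{-1}(K)$. By periodicity and \eqref{eq:two}, $P(D)/2=\mu(Q)\le\Hm^{n-1}(K)$. Since $|D|=|\T_L|$, this gives $\F(L)\le\A(L)$.
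\end{proof}

The next construction is a variant of a standard one in segregation problems; cf.~\cite{CTV05}. For $w\ge0$ with compact support, set
\[
\widehat w=\Big(w-\max_{g\in L\setminus\{0\}}w(\cdot+g)\Big)_+ .
\]

\begin{lemma}[Segregated competitors]\label{l:hat}
If $w\geq0$ is Lipschitz with compact support, then $\int|\nabla\widehat w|^2\ge\Lambda(L)\int\widehat w^2$.
\end{lemma}

\begin{proof}
If $\widehat w$ were positive at both $x$ and $x+g$ with $g\ne0$, we would have $w(x)>w(x+g)>w(x)$. So $\pr$ is injective on the open set $\{\widehat w>0\}$. By Lemma \ref{l:lift}, the Lipschitz function $v=\sum_g\widehat w(\cdot+g)$ on $\T_L$ has a spanning zero set. It has the same $L^2$ norm and Dirichlet energy as $\widehat w$.
\end{proof}

\subsection{Proof of Theorem \ref{t:stability}}
All functions in this proof are non-negative, and $\Lambda=\Lambda(L)$. Fix $R$ and $\chi\in C_c^\infty(B_R)$ with $\int\chi^2=1$ and $\int|\nabla\chi|^2\le\e/2$.

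\medskip
\noindent{\it Step 1 (zero overlap).} Let $w\in W^{1,2}_0(B_R)$ with $\Ov(w)=0$, so that $\widehat w=w$ a.e. Choose Lipschitz functions $w_j\to w$ in $W^{1,2}$ with support in $B_R$. Only finitely many translates meet $B_R$, and finite maxima are continuous in $W^{1,2}$. Hence $\widehat w_j\to w$ in $W^{1,2}$, and Lemma \ref{l:hat} gives $\int|\nabla w|^2\ge\Lambda\int w^2$.

\medskip
\noindent{\it Step 2 (bounded support).} We claim that, for some $\kappa$, \eqref{eq:stability} holds on $W^{1,2}_0(B_R)$ with $\e/2$ in place of $\e$. Otherwise there are $w_j\in W^{1,2}_0(B_R)$ with
\[
\int w_j^2=1,\qquad \int|\nabla w_j|^2+j\Ov(w_j)<\Lambda-\e/2 .
\]
A subsequence converges weakly in $W^{1,2}$ and strongly in $L^2$. Its limit has norm one, zero overlap and energy at most $\Lambda-\e/2$, contradicting Step 1. By translation invariance, the same $\kappa$ works in every ball of radius $R$.

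\medskip
\noindent{\it Step 3 (localization).} For $w\in W^{1,2}(\R^n)$ and $y\in\R^n$ put $w_y=w\,\chi(\cdot-y)$. Then $\int w_y(x)^2\,dy=w(x)^2$. Since the integral of a maximum is at least the maximum of the integrals, $\int\Ov(w_y)\,dy\le\Ov(w)$. Since $\int\chi\nabla\chi=0$,
\[
\iint|\nabla w_y|^2\,dx\,dy=\int|\nabla w|^2+\int|\nabla\chi|^2\int w^2 .
\]
Applying Step 2 to $w_y$ and integrating in $y$ proves \eqref{eq:stability}.

\medskip
\noindent{\it Step 4 (the constant for $L=\Z$).} By density, let $w$ be Lipschitz with compact support, and write $w_g=w(\cdot+g)$. Define Lipschitz functions on $\T=\R/\Z$ by
\[
m=\max_gw_g,\qquad r=\min_{h\in\Z}\Big(\sum_{g\ne h}w_g^2\Big)^{1/2}.
\]
On $\{m=w_h\}$ we have $r^2=\sum_{g\ne h}w_g^2$. Hence $m^2+r^2=\sum_gw_g^2$ and $(m')^2+(r')^2\le\sum_g(w_g')^2$ a.e., which give
\begin{equation}\label{eq:mr}
\int_\T r^2=\Ov(w),\qquad \int_\T m^2=\int_\R w^2-\Ov(w),\qquad\int_\T (m')^2+(r')^2\le\int_\R (w')^2 .
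\end{equation}
At some point $x_0$ the maximum is attained twice. Indeed, otherwise the maximizing index $g(x)$ would be locally constant on $\R$, whereas $g(x+1)=g(x)-1$. Thus $m(x_0)\le r(x_0)$. After a translation, $x_0=1/2$.

Let $\eta=\e/(2\pi^2)$, $\omega=\pi(1-\eta)$ and $a=2\omega\tan(\omega/2)\le4/\eta$. The function $\phi(x)=\cos\omega x$ is positive on $[-\frac12,\frac12]$, and an integration by parts gives
\[
0\le\int_{-1/2}^{1/2}\phi^2\big((m/\phi)'\big)^2=\int_\T\big((m')^2-\omega^2m^2\big)+a\,m(x_0)^2 .
\]
Furthermore,
\[
a\,m(x_0)^2\le a\,r(x_0)^2\le a\int_\T\big(r^2+2|rr'|\big)\le\int_\T(r')^2+(a+a^2)\int_\T r^2 .
\]
Combining these with \eqref{eq:mr}, we get $\omega^2\int w^2\le\int(w')^2+(a+a^2+\pi^2)\Ov(w)$. Since $\omega^2\ge\pi^2-\e$ and $a\le C/\e$, the proof is complete. \qed

\section{From functions to spanning sets}\label{s:upper}

All of our upper bounds come from the following construction.

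\begin{theorem}[Spanning sets from spanning functions]\label{t:upper}
Let $v$ be admissible in \eqref{eq:Lambda}. There is a closed spanning set $K\subset\T_L$ such that each component of $\T_L\setminus K$ lies in a translate of $\{v>0\}$, and
\[
\frac{\Hm^{n-1}(K)}{|\T_L|}\le\Big(2\int_{\T_L}|\nabla v|^2\Big)^{1/2}.
\]
\end{theorem}

\begin{proof}
\noindent{\it Step 1 (construction).} Set $\rho=v^2$, and let $\Pi$ be a Poisson process on $\T_L\times(0,\infty)$ with Lebesgue intensity. The score of an atom $(y,s)$ at the point $x$ is $\rho(x-y)/s$. Let $M(x)$ be the supremum of the scores. For $b>0$, the set of $(y,s)$ with score greater than $b$ has measure $\int\rho/b=1/b$, so
\begin{equation}\label{eq:void}
\Prob(M(x)\le b)=e^{-1/b}.
\end{equation}
Almost surely the points $y$ are dense, so finitely many of the open sets $y+\{v>0\}$ cover $\T_L$. Then $\inf M>0$, and only the finitely many atoms with $s\le\max\rho/\inf M$ can realize $M$.

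Let $K$ be the closed set where at least two atoms realize $M$. On a component of $\T_L\setminus K$ the winning atom $(y,s)$ is constant, so the component lies in $y+\{v>0\}$. This set contains no non-contractible loop. Hence $K$ is spanning.

\medskip
\noindent{\it Step 2 (expected area).} Let $\Sigma=\Sigma(y,s,y',s')$ be the set where $\rho(x-y)/s=\rho(x-y')/s'>0$. We sum over unordered pairs of atoms. By the multivariate Mecke formula \cite[Theorem 4.4]{LP18}, the expectation is computed by integrating over the pair and replacing the other atoms by a copy of $\Pi$. With \eqref{eq:void}, this gives
\begin{equation}\label{eq:mecke}
\E\,\Hm^{n-1}(K)\le\frac12\iint_{\T_L^2}dy\,dy'\int_0^\infty\!\!\int_0^\infty ds\,ds'\int_\Sigma e^{-s/\rho(x-y)}\,d\Hm^{n-1}(x).
\end{equation}
Fix $y,y'$. The function $h(x)=\log\rho(x-y)-\log\rho(x-y')$ is locally Lipschitz on the open set where both densities are positive. Substitute $s'=se^{-z}$, so that $\Sigma=\{h=z\}$. For a.e.\ $z$ this set has $\sigma$-finite measure, which justifies the use of Tonelli's theorem in \eqref{eq:mecke}. On $\{h=z\}$,
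\[
\int_0^\infty se^{-z}e^{-s/\rho(x-y)}\,ds=e^{-z}\rho(x-y)^2=\rho(x-y)\rho(x-y').
\]
By the coarea formula, the three inner integrals in \eqref{eq:mecke} equal $\int|\nabla h|\,\rho(x-y)\rho(x-y')\,dx$. Let $X,X'$ be independent with density $\rho$. Integrating in $y,y'$, we find
\[
\E\,\Hm^{n-1}(K)\le\frac{|\T_L|}{2}\,\E\big|\nabla\log\rho(X)-\nabla\log\rho(X')\big| .
\]
The vector $\nabla\log\rho(X)$ has mean $\int\nabla\rho=0$ and second moment $4\int|\nabla v|^2$. By the Cauchy--Schwarz inequality, the last expectation is at most $(8\int|\nabla v|^2)^{1/2}$. Some realization of $K$ therefore satisfies the required bound.
\end{proof}

\section{Lower bounds for partitions}\label{s:lower}

In this section we turn lower bounds for Dirichlet energies into lower bounds for area. The hypothesis says that a function concentrated near a cell, in an entropic sense, has energy at least $\lambda$.

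\begin{definition}[Confining sets]\label{d:confining}
Let $\lambda>0$ and $U\ge1$. A set $E\subset\R^n$ with $0<|E|<\infty$ is {\bf $(\lambda,U)$-confining} if, for all $t>0$ and all non-negative $f\in W^{1,2}(\R^n)$ with $\int f^2=1$,
\[
\int f^2\log\frac1{G_t*\one_E}\le U\qquad\Longrightarrow\qquad\int|\nabla f|^2\ge\lambda .
\]
\end{definition}

\begin{theorem}[Area of partitions into confining cells]\label{t:lower}
Let $\lambda>0$, $U\ge1$ and $\theta=(1-6U^{-1/2})\sqrt{2\lambda}$.

\smallskip
\noindent{\bf (i):} If $\{E_i\}_{i\ge0}$ is a partition of $\R^n$ and $E_i$ is $(\lambda,U)$-confining for each $i\ge1$, then $\mu(\R^n)\ge\theta\sum_{i\ge1}|E_i|$.

\smallskip
\noindent{\bf (ii):} If $D$ is admissible in \eqref{eq:F} and $(\lambda,U)$-confining, then $P(D)/(2|D|)\ge\theta$.
\end{theorem}

\subsection{Gaussian partitions with many cells}
Let $\gamma_n$ be the standard Gaussian measure on $\R^n$, and $P_\gamma$ the perimeter weighted by its density. We use the following form of the Gaussian multi-bubble theorem.

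\begin{theorem}[Milman--Neeman \cite{MN22}]\label{t:MN}
Let $2\le q\le n$, and let $p_1,\dots,p_q>0$ have sum $1$. There is $a\in\R^q$ such that the sets
\[
S_i=\{x\in\R^n: x_i+a_i>x_j+a_j\text{ for all }j\le q,\ j\ne i\},\qquad i=1,\dots,q,
\]
satisfy $\gamma_n(S_i)=p_i$. Every partition $\{E_i\}_{i=1}^q$ of $\R^n$ with $\gamma_n(E_i)=p_i$ satisfies $\sum_iP_\gamma(E_i)\ge\sum_iP_\gamma(S_i)$.
\end{theorem}

The sets $S_i$ are the Voronoi cells of $q$ equidistant points. Define $\Psi(0)=0$ and
\[
\Psi(p)=p\,\big(\sqrt{\log(1/p)}-4\big)_+\qquad\text{for }0<p\le1.
\]

\begin{lemma}[Local area bound]\label{l:gauss}
Every partition $\{E_i\}$ of $\R^n$ satisfies
\begin{equation}\label{eq:gauss}
\frac12\sum_iP_\gamma(E_i)\ge\sum_i\Psi(\gamma_n(E_i)).
\end{equation}
Consequently, if its interface measure $\mu$ is locally finite, then
\begin{equation}\label{eq:local}
\sqrt{2t}\,(G_t*\mu)(x)\ge\sum_i\Psi\big((G_t*\one_{E_i})(x)\big)\qquad\text{for all }x\in\R^n,\ t>0.
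\end{equation}
\end{lemma}

\begin{proof}
Inequality \eqref{eq:local} is \eqref{eq:gauss} for the partition $\{(E_i-x)/\sqrt{2t}\}$, so we prove \eqref{eq:gauss}.

\medskip
\noindent{\it Step 1 (reduction to the model).} Discard null cells. Merging all cells of index at least $q$ does not increase the left side, and $\Psi\ge0$. Letting $q\to\infty$, it suffices to treat a finite number $q\ge2$ of cells. Replacing $E_i$ by $E_i\times\R^q$ changes neither side, so we may assume $n\ge q$. By Theorem \ref{t:MN} we may take $E_i=S_i$.

The outer normal of $S_i$ on its face with $S_j$ is $(e_j-e_i)/\sqrt2$. The divergence theorem thus gives $\int_{S_i}x_i\,d\gamma_n=P_\gamma(S_i)/\sqrt2$. If $X$ is a standard Gaussian vector and $J$ is the index maximizing $X_i+a_i$, we obtain
\begin{equation}\label{eq:model}
\frac12\sum_iP_\gamma(S_i)=\frac{1}{\sqrt2}\,\E X_J .
\end{equation}

\medskip
\noindent{\it Step 2 (a comparison index).} Let $J'$ be any random index with the same law $(p_i)$ as $J$. Since $X_J+a_J\ge X_{J'}+a_{J'}$ and $\E a_J=\E a_{J'}$, we have $\E X_J\ge\E X_{J'}$.

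Let $\Phi$ be the standard normal distribution function and $\psi(\tau)=\Phi^{-1}(e^{-\tau})$. Then $X_i=\psi(\tau_i)$, where the $\tau_i$ are independent exponential variables of mean one. Let $J'$ minimize $\tau_i/p_i$, and let $\xi$ be the minimum. For $s\geq 0$,
\[
\Prob(J'=i,\ \xi>s)=\int_s^\infty p_ie^{-p_ir}e^{-(1-p_i)r}\,dr=p_ie^{-s}.
\]
So $J'$ has law $(p_i)$, and $\xi$ is exponential of mean one and independent of $J'$. Therefore $\E X_{J'}=\sum_ip_i\,\E\psi(p_i\xi)$. By the elementary estimate of Lemma \ref{l:quantile}, this is at least $\sqrt2\sum_i\Psi(p_i)$. We conclude by \eqref{eq:model}.
\end{proof}

\subsection{Growth of entropy and proof of Theorem \ref{t:lower}}
Because of the square root in $\Psi$, a lower bound on the mean of $\log(1/p)$ would not be enough. We control its lower tail through a R\'enyi entropy.

\begin{lemma}[Heat flow of a confining set]\label{l:entropy}
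Let $E$ be $(\lambda,U)$-confining. Set $\beta=U^{-1/2}$ and $t_*=(1+\beta)U/(4\lambda)$. Then, with $\theta$ as in Theorem \ref{t:lower},
\[
\int_{\R^n}\Psi(G_{t_*}*\one_E)\ge\sqrt{2t_*}\;\theta\,|E| .
\]
\end{lemma}

\begin{proof}
Write $p_t=G_t*\one_E$, so that $0<p_t\le1$ and $p_t/|E|$ is a probability density. Define
\[
u(t)=-\frac1\beta\log\Big(\frac1{|E|}\int p_t^{1+\beta}\Big)\ge0,\qquad f_t=\Big(\frac{p_t^{1+\beta}}{\int p_t^{1+\beta}}\Big)^{1/2}.
\]

\noindent{\it Step 1: $u(t_*)\ge U$.} By the Cauchy--Schwarz inequality, $|\nabla p_t|^2/p_t\le\one_E*(|\nabla G_t|^2/G_t)\in L^1$. So $f_t\in W^{1,2}$. Also $\nabla p_t\in L^1$, and $t\mapsto p_t$ is $C^1$ from $(0,\infty)$ to $L^1$ with derivative $\Delta p_t$. We may therefore differentiate and integrate by parts to get
\begin{equation}\label{eq:uprime}
u'(t)=(1+\beta)\frac{\int p_t^{\beta-1}|\nabla p_t|^2}{\int p_t^{1+\beta}}=\frac4{1+\beta}\int|\nabla f_t|^2 .
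\end{equation}
The ratio of the probability densities $f_t^2$ and $p_t/|E|$ is $p_t^\beta e^{\beta u(t)}$. Since relative entropy is non-negative,
\[
\int f_t^2\log\frac1{p_t}\le u(t).
\]
Suppose that $u(t_*)<U$. Then $u<U$ on $(0,t_*]$, because $u$ is non-decreasing. Definition \ref{d:confining} and \eqref{eq:uprime} give $u'\ge4\lambda/(1+\beta)$ on this interval. Hence $u(t_*)\ge U$, a contradiction.

\medskip
\noindent{\it Step 2: conclusion.} Let $X$ have density $p_{t_*}/|E|$, and put $Y=\log(1/p_{t_*}(X))\ge0$. Step 1 says that $\E e^{\beta(U-Y)}\le1$. Since $z_+\le e^{\beta z}/\beta$, it follows that $\E(U-Y)_+\le1/\beta=\sqrt U$. The inequality $\sqrt Y\ge\sqrt U-(U-Y)_+/\sqrt U$ then gives $\E\sqrt Y\ge\sqrt U-1$. Thus
\[
\frac1{\sqrt{2t_*}\,|E|}\int\Psi(p_{t_*})\ge\frac{(\sqrt U-5)_+}{\sqrt{2t_*}}=\sqrt{2\lambda}\,\frac{(1-5\beta)_+}{\sqrt{1+\beta}}\ge\sqrt{2\lambda}\,(1-6\beta).\qedhere
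\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lower}]
We may assume that $\mu(\R^n)<\infty$ in (i) and $P(D)<\infty$ in (ii). Take $t=t_*$ in \eqref{eq:local}, noting that $t_*$ depends only on $\lambda$ and $U$. For (i), drop the term $i=0$, integrate over $\R^n$, and apply Lemma \ref{l:entropy} to each remaining cell. For (ii), use the partition $\{D+g\}$ and integrate over $Q$. By periodicity, the left side becomes $\sqrt{2t_*}\,\mu(Q)=\sqrt{2t_*}\,P(D)/2$ and the right side becomes $\int_{\R^n}\Psi(G_{t_*}*\one_D)$. Lemma \ref{l:entropy} again concludes.
\end{proof}

\section{Optimal foams: Proofs of Theorems \ref{t:cubes}, \ref{t:kelvin} and \ref{t:general}}\label{s:main}

\subsection{Powers of a torus: Proofs of Theorems \ref{t:cubes} and \ref{t:general}}
The error $\kappa U$ in the next lemma does not depend on the number of factors.

\begin{lemma}[Fundamental domains are confining]\label{l:tensor}
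Let $L$, $\e$, $\kappa$ be as in Theorem \ref{t:stability}, let $U\ge1$, and suppose that
\[
\lambda=k(\Lambda(L)-\e)-\kappa U>0.
\]
Then every set $D\subset\R^{nk}$ admissible for $\F(L^k)$ is $(\lambda,U)$-confining.
\end{lemma}

\begin{proof}
Let $p=G_t*\one_D$, and let $f\in W^{1,2}$ be non-negative with $\int f^2=1$ and $\int f^2\log(1/p)\le U$. Let $X=(X_1,\dots,X_k)$ have density $f^2$, and write $X_j=Y_j+N_j$ with $Y_j\in Q$ and $N_j\in L$. Since the translates of $D$ form a partition, $g\mapsto p(y+g)$ is a probability vector on $L^k$ for each $y$. By Gibbs' inequality, the conditional Shannon entropy satisfies
\[
H(N\mid Y)\le\E\log\frac1{p(Y+N)}\le U .
\]
By the chain rule, and since conditioning does not increase entropy,
\begin{equation}\label{eq:chain}
\sum_{j=1}^kH\big(N_j\mid Y,(N_i)_{i\ne j}\big)\le\sum_{j=1}^kH\big(N_j\mid Y,(N_i)_{i<j}\big)=H(N\mid Y)\le U .
\end{equation}

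For $x'=(x_i)_{i\ne j}$, let $f_{j,x'}$ be $f$ viewed as a function of $x_j\in\R^n$. The conditioning on the left of \eqref{eq:chain} amounts to fixing $Y_j=y$ and $(X_i)_{i\ne j}=x'$. These variables have density $Z(y,x')=\sum_{g\in L}f_{j,x'}(y+g)^2$, and the conditional law of $N_j$ is $g\mapsto f_{j,x'}(y+g)^2/Z(y,x')$. A probability vector $(q_g)$ has entropy at least $-\log\max_g q_g\ge1-\max_g q_g$. So \eqref{eq:chain} implies
\[
\sum_{j=1}^k\int\Ov(f_{j,x'})\,dx'\le U .
\]
For a.e.\ $x'$ the function $f_{j,x'}$ lies in $W^{1,2}(\R^n)$. We apply \eqref{eq:stability} to it, integrate in $x'$ and sum over $j$. This gives $\int|\nabla f|^2+\kappa U\ge k(\Lambda(L)-\e)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
Theorem \ref{t:upper} gives $\A(L)\le\sqrt{2\Lambda(L)}$. If $v$ is admissible for $\Lambda(L)$, then $v(x_1)\cdots v(x_k)$ is admissible for $\Lambda(L^k)$, because a non-contractible loop has a non-contractible projection to some factor. Its energy is $k\int|\nabla v|^2$. With Lemma \ref{l:lift}, we obtain
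\begin{equation}\label{eq:up}
\F(L^k)\le\A(L^k)\le\sqrt{2k\Lambda(L)} .
\end{equation}
On the other hand, Lemma \ref{l:tensor} and Theorem \ref{t:lower}.(ii) give
\begin{equation}\label{eq:down}
\F(L^k)\ge(1-6U^{-1/2})\sqrt{2\big(k(\Lambda(L)-\e)-\kappa U\big)_+}
\end{equation}
for all $\e\in(0,1)$ and $U\ge1$. Divide by $\sqrt k$ and let $k\to\infty$. Then let $U\to\infty$ and $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cubes}]
Take $L=\Z$ and $k=d$, and recall that $\Lambda(\Z)=\pi^2$. The upper bound is \eqref{eq:up}. For the lower bound we may assume that $d$ is large. Choose $\e=d^{-1/5}$ and $U=d^{2/5}$ in \eqref{eq:down}. Then $U^{-1/2}=d^{-1/5}$ and $\kappa U\le C\e^{-2}U=Cd^{4/5}$, which gives the claim.
\end{proof}

\subsection{Kelvin's problem: Proof of Theorem \ref{t:kelvin}}
We use Stirling's formula and the asymptotics $j_{\nu,1}=\nu+O(\nu^{1/3})$ for the first zero of the Bessel function $J_\nu$. For the unit ball of $\R^d$ and its first Dirichlet eigenvalue, they give
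\begin{equation}\label{eq:ball}
|B_1|^{2/d}=\frac{2\pi e}{d}\Big(1+O\Big(\frac{\log d}d\Big)\Big),\qquad\lambda_1(B_1)=\frac{d^2}4\big(1+O(d^{-2/3})\big).
\end{equation}

\noindent{\it To prove (i)}: The sharp Euclidean logarithmic Sobolev inequality \cite{Sta59,Wei78} states that
\[
\int|\nabla f|^2\ge\frac{\pi ed}2\exp\Big(\frac2d\int f^2\log f^2\Big)\qquad\text{if }f\in W^{1,2}(\R^d),\ \int f^2=1.
\]
Let $0<|E|\le1$ and $p=G_t*\one_E$, and suppose that $\int f^2\log(1/p)\le U$. Integrating the pointwise inequality $f^2\log f^2\ge f^2\log p+f^2-p$, we get
\[
\int f^2\log f^2\ge-U+1-|E|\ge-U.
\]
So $E$ is $(\lambda,U)$-confining with $\lambda=\frac{\pi ed}2e^{-2U/d}$. Discard null cells and apply Theorem \ref{t:lower}.(i) with $U=d^{2/3}$. This proves (i), because
\[
\theta=(1-6d^{-1/3})\,e^{-d^{-1/3}}\sqrt{\pi ed}\ \ge\ (1-7d^{-1/3})\sqrt{\pi ed}.
\]

\medskip
\noindent{\it To prove (ii)}: Let $B$ be a ball of volume $d^{-2}$ and $\lambda=\lambda_1(B)$. By \eqref{eq:ball} and scaling, $\lambda=\frac{\pi ed}2(1+O(d^{-2/3}))$. Let $w\ge0$ be the first eigenfunction, extended by zero, with $\int w^2=1$. The function
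\[
\varphi(g)=\int_B\big(w^2+\lambda^{-1}|\nabla w|^2\big)(x+g)\,dx
\]
is continuous with compact support, and $\int_{\R^d}\varphi=2d^{-2}$. Siegel's mean value theorem \cite{Sie45} says that the average of $\sum_{g\in L\setminus\{0\}}\varphi(g)$ over lattices of covolume one equals $\int\varphi$. Fix such a lattice $L$ for which the sum is at most $2d^{-2}$.

Put $b=\max_{g\in L\setminus\{0\}}w(\cdot+g)$. Almost everywhere, $b$ and $\nabla b$ agree with the value and gradient of one of these translates. Hence $\int_B(b^2+\lambda^{-1}|\nabla b|^2)\le2d^{-2}$. Since $\widehat w=(w-b)_+$ vanishes outside $B$,
\[
\|\widehat w\|_{L^2}\ge1-\frac{\sqrt2}d,\qquad\|\nabla\widehat w\|_{L^2}\le\sqrt\lambda\,\Big(1+\frac{\sqrt2}d\Big).
\]
Lemma \ref{l:hat} gives $\Lambda(L)\le(1+C/d)\lambda$. Now (ii) follows from $\F(L)\le\A(L)\le\sqrt{2\Lambda(L)}$.

\medskip
\noindent{\it To deduce the asymptotics of $\K(d)$}: A periodic partition satisfies $\mu(B_R)/|B_R|\to\mu(Q)/|Q|$. So $\K(d)\le\F(L)$ for the lattice in (ii).

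Conversely, consider any partition with $|E_i|\le1$ for all $i$, and $R$ with $\mu(B_R)<\infty$. The sets $E_i\cap B_R$ and the exterior cell $\R^d\setminus B_R$ have finite perimeter and form a new partition. By \eqref{eq:two}, its interface measure has mass at most $\mu(B_R)+\Hm^{d-1}(\partial B_R)$. Applying (i) to it, we obtain
\begin{equation}\label{eq:inball}
\frac{\mu(B_R)}{|B_R|}\ge(1-7d^{-1/3})\sqrt{\pi ed}-\frac dR .
\end{equation}
Letting $R\to\infty$ finishes the proof. \qed

\subsection{Random partitions: Proof of Corollary \ref{c:sep}}
Let
\[
c_d=\fint_{\mathbb S^{d-1}}|\sigma_1|\,d\sigma=\sqrt{\frac2{\pi d}}\,\big(1+O(1/d)\big).
\]
For a set of locally finite perimeter, the directional derivatives satisfy $\fint|D_\sigma\one_E|\,d\sigma=c_d|D\one_E|$. Since $c_d\sqrt2\,d=(1+O(1/d))\,2\sqrt{d/\pi}$, it suffices to show that $\SEP(d)/c_d=(1+O(d^{-1/3}))\sqrt2\,d$.

\medskip
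\noindent{\it Lower bound}: Let $\ell$ be admissible with constant $s$, and let $E_i=\{\ell=i\}$. By lower semicontinuity of the total variation,
\[
\frac12\sum_i|D_\sigma\one_{E_i}|(B_R)\le\liminf_{j\to\infty}\,j\,\big|\{x\in B_R:\ell(x+\sigma/j)\ne\ell(x)\}\big| .
\]
Average in $\sigma$, take expectations and use Fatou's lemma. Almost surely each cell has finite variation in almost every direction, hence finite perimeter in $B_R$, and $c_d\,\E\mu(B_R)\le s|B_R|$. By the isodiametric inequality, $|E_i|\le|B_{1/2}|$. Rescaling \eqref{eq:inball}, letting $R\to\infty$ and using \eqref{eq:ball}, we get
\[
\frac s{c_d}\ge(1-7d^{-1/3})\sqrt{\pi ed}\;|B_{1/2}|^{-1/d}\ge(1-Cd^{-1/3})\sqrt2\,d .
\]

\medskip
\noindent{\it Upper bound}: Apply Theorem \ref{t:upper} with $L=2\Z^d$ and with $v$ the normalized first eigenfunction of $B_{1/2}$, extended by zero to $\T_L$. The components $E_i$ of $\R^d\setminus\pr^{-1}(K)$ each lie in a ball of diameter one. They form a periodic partition, and by \eqref{eq:two} and \eqref{eq:ball},
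\[
\frac{\mu(Q)}{|Q|}\le\sqrt{2\lambda_1(B_{1/2})}\le(1+Cd^{-2/3})\sqrt2\,d .
\]
Divide the null set $\pr^{-1}(K)$ into countably many further cells of diameter at most one. Let $\ell(x)$ be the index of the cell containing $\mathcal Rx+Z$, where the rotation $\mathcal R$ and the point $Z\in Q$ are independent and uniformly distributed. For $h=|x-y|$, periodicity and the translation estimate for $BV$ functions give
\begin{align*}
\Prob(\ell(x)\ne\ell(y))&=\fint_{\mathbb S^{d-1}}\frac1{2|Q|}\sum_i\int_Q|\one_{E_i}(z+h\sigma)-\one_{E_i}(z)|\,dz\,d\sigma\\
&\le\fint_{\mathbb S^{d-1}}\frac h{2|Q|}\sum_i|D_\sigma\one_{E_i}|(Q)\,d\sigma=c_d\,\frac{\mu(Q)}{|Q|}\,h .
\end{align*}
This is the required upper bound. \qed

\appendix

\section{An estimate for Gaussian quantiles}

\begin{lemma}\label{l:quantile}
Let $\psi(\tau)=\Phi^{-1}(e^{-\tau})$, and let $\xi$ be exponential of mean one. For $0<p\le1$,
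\[
\E\,\psi(p\xi)\ge\sqrt2\,\big(\sqrt{\log(1/p)}-4\big)_+ .
\]
\end{lemma}

\begin{proof}
Since $\psi$ is decreasing and $\psi(\xi)$ is standard normal, $\E\psi(p\xi)\ge0$. We next claim that
\begin{equation}\label{eq:psi}
\psi(\tau)\ge\sqrt{2\log_+(1/\tau)}-3-\sqrt{2\tau}\qquad\text{for all }\tau>0.
\end{equation}
Write $z=\psi(\tau)$. If $z\ge0$, integrating the Gaussian density over $[z,z+1]$ gives
\[
\tau\ge1-e^{-\tau}=1-\Phi(z)\ge(2\pi)^{-1/2}e^{-(z+1)^2/2}.
\]
Hence $\sqrt{2\log_+(1/\tau)}\le z+1+\sqrt{\log2\pi}\le z+3$. If $z<0$, then $\tau>\log2$, so $\sqrt{2\log_+(1/\tau)}\le1$. In this case $e^{-\tau}=\Phi(z)\le e^{-z^2/2}$, so $z\ge-\sqrt{2\tau}$. This proves \eqref{eq:psi}.

Finally, $\log(1/p)\le\log_+(1/(p\xi))+\xi$ and $p\xi\le\xi$. Since $\E\sqrt\xi=\sqrt\pi/2$, \eqref{eq:psi} yields
\[
\frac1{\sqrt2}\,\E\psi(p\xi)\ge\sqrt{\log(1/p)}-\sqrt\pi-\frac3{\sqrt2}\ge\sqrt{\log(1/p)}-4 .\qedhere
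\]
\end{proof}

\end{document}
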